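\documentclass[english]{amsart}

\usepackage{mathrsfs}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\bf R}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[Finite symmetry groups of bound states]{The finite symmetry groups of bound states of semilinear elliptic problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $N\geq 2$ and every subcritical $p>1$, we prove that each finite subgroup of $O(N)$ is the full symmetry group of infinitely many finite energy solutions of
\[
\Delta u-u+|u|^{p-1}u=0
\]
in $\R^N$. One can also prescribe which symmetries reverse the sign of the solution, and the only obstruction is that no reflection may do so. For each such choice, the number of non congruent solutions with energy at most $E$ grows faster than any power of $E$.
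\end{abstract}

\maketitle

\section{Introduction}

This paper determines the finite groups which occur as symmetry groups of finite energy solutions of
\begin{equation}\label{eq:nls}
\Delta u-u+f(u)=0
\end{equation}
in $\R^N$, $N\geq2$. The model nonlinearity, which comes from the standing waves of the Schr\"odinger and Klein--Gordon equations, is $f(u)=|u|^{p-1}u$ with $p>1$ and $(N-2)p<N+2$. A {\em bound state} is a nonzero bounded classical solution which belongs to $H^1(\R^N)$. Its energy is
\[
\mathcal E(u):=\int_{\R^N}\Big(\frac{|\nabla u|^2+u^2}{2}-\int_0^uf\Big)\,dx .
\]
Two bound states $u,u'$ are {\em congruent} if $u'=\pm u\circ g$ for some isometry $g$ of $\R^N$. We write $\Sym(u)$ for the group of all isometries $g$ such that $u\circ g=\pm u$.

We assume throughout that:
\begin{enumerate}
\item[(H.1)] $f$ is odd, of class $C^{1,\mu}_{\rm loc}$ for some $\mu\in(0,1)$, and $f'(0)=0$.
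\item[(H.2)] Equation \eqref{eq:nls} has a positive radial solution $w$ tending to $0$ at infinity, and the bounded kernel of $\Delta-1+f'(w)$ is spanned by $\partial_1w,\dots,\partial_Nw$.
\end{enumerate}
Both hold for the model nonlinearity, by \cite{BL}, \cite{Kw} and \cite[Appendix C]{NT}.

Here is what is known in the model case. Positive bound states are radial \cite{GNN}, and there are infinitely many radial ones which change sign \cite{BL}. Nonradial bound states were obtained by variational methods by Bartsch and Willem \cite{BW} for $N=4$ and $N\geq6$, and by Lorca and Ubilla \cite{LU} for $N=5$; see \cite{Me} for general nonlinearities. These methods impose a large group of symmetries. For every $N\geq2$, Musso, Pacard and Wei \cite{MPW} glued copies of $\pm w$ into solutions invariant under $D_k\times O(N-2)$, $k\geq7$, whose nondegeneracy is studied in \cite{AMW}. For an equation with a potential, tetrahedral symmetry is obtained in \cite{KL}.

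The closest result to ours is that of Ao, Musso, Pacard and Wei \cite{AMPW}: when $N=2$ and $f(u)=u^3$, infinitely many bound states have no symmetry. They point out that their construction allows other nonlinearities, and that their planar configurations can be placed in $\R^N$, where the solutions are then $O(N-2)$-invariant. They leave aside non planar configurations, for which examples are hard to find. To our knowledge, no bound state in dimension $N\geq3$ has been shown to have a finite symmetry group. One is led to ask:

\begin{center}
{\em Which finite groups are the symmetry group of a bound state?}
\end{center}

We give a complete answer, signs included. A {\em reflection} always means the orthogonal symmetry with respect to a hyperplane, its {\em mirror}. We let $O(d)\times O(N-d)$ act on $\R^N=\R^d\times\R^{N-d}$; the main case below is $d=N$.

\begin{theorem}\label{th:main}
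Assume {\rm (H.1)} and {\rm (H.2)}. Let $2\leq d\leq N$, let $G$ be a finite subgroup of $O(d)$ and let $\chi:G\to\{\pm1\}$ be a homomorphism. The following are equivalent:
\begin{enumerate}
\item[(i)] $\chi(\sigma)=1$ for every reflection $\sigma\in G$.
\item[(ii)] Some bound state satisfies $u\circ g=\chi(g)\,u$ for all $g\in G$.
\item[(iii)] Infinitely many pairwise non congruent bound states satisfy
\[
\Sym(u)=G\times O(N-d)\qquad\text{and}\qquad u\circ g=\chi(g)\,u\quad\text{for all }g\in G .
\]
\end{enumerate}
In this case, for every $M>0$ and all $E$ large enough, at least $E^M$ pairwise non congruent bound states as in {\rm (iii)} have energy at most $E$.
\end{theorem}

Taking $d=N$ and $\chi=1$ gives the following.

\begin{corollary}
In every dimension $N\geq2$, every finite subgroup of $O(N)$ is the full symmetry group of infinitely many non congruent bound states. In particular, infinitely many bound states have no symmetry at all.
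\end{corollary}

The implication (ii)$\Rightarrow$(i) is the half space theorem of Esteban and Lions \cite{EL}. The content of Theorem~\ref{th:main} is that there is no other obstruction. In the plane this yields the list of all symmetry groups of bound states, finite or not. For $N\geq 3$ we do not classify the groups of positive dimension; see section~\ref{se:ex}.

\section{Description of the construction and comments}

We look for solutions close to $\sum_{z\in Z}\eta_z\,w(\cdot-z)$, where $\eta_z=\pm1$ and the points of $Z$ are spread along the edges of a large network, at mutual distance about $\ell\gg1$. Neighbors of equal sign attract each other and neighbors of opposite sign repel each other, so each edge behaves like a stiff rod under tension or compression. We need a symmetric network of such rods which is in nondegenerate equilibrium. Its angles must exceed $\pi/3$, so that only consecutive points interact at main order.

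This scheme is that of \cite{MPW,AMPW}, and it goes back to the work of Kapouleas on constant mean curvature surfaces \cite{K}. The Lyapunov--Schmidt reduction, the use of a discrete Laplacian along the edges and the final Pohozaev argument follow \cite{MPW,AMPW}. We include their proofs in the form needed here.

What is new is the construction of the networks. Only one explicit network is analyzed: a planar {\em wheel} made of two concentric polygons joined by spokes. It is the configuration of \cite{MPW}, except that the two polygons have comparable sizes. Being nondegenerate, a wheel responds to weak forces like a rigid body. We place small wheels at the vertices of a $G$-invariant graph, which need not be balanced and may have small angles, and we join them by bundles of rods carrying forces of order $\ell^{-3}$. For these forces, equilibrium is a linear condition and nondegeneracy is the nonvanishing of a determinant. We show that this determinant is not identically zero by continuing the rods analytically to complex rods of length zero. Rods cross the mirrors of $G$ orthogonally, and condition (i) is needed only to assign signs to them.

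The mechanical language is borrowed from rigidity theory, in particular from prestressed frameworks \cite{CW} and body-bar frameworks \cite{T}, but no result from these papers is used.

Sections~\ref{se:net} and \ref{se:sym} construct the networks, and section~\ref{se:app} the sets $Z$. Sections~\ref{se:lin} and \ref{se:proj} contain the reduction. The proof is completed in section~\ref{se:ex1}.

\section{Networks}\label{se:net}

\subsection{The interaction function}
Let $K=K(|x|)$ be the decaying fundamental solution of $1-\Delta$ in $\R^N$. Set $\Upsilon:=-K'$ and $k(s):=-s\Upsilon'(s)/\Upsilon(s)$. The expansions of Bessel functions give, as $s\to\infty$,
\begin{equation}\label{eq:ups}
\Upsilon(s)\sim C\,s^{\frac{1-N}{2}}e^{-s},\qquad k(s)=s+\tfrac{N-1}{2}+O(s^{-1}),\qquad \Upsilon''=O(\Upsilon),
\end{equation}
with $C>0$. We have $w=K*f(w)$. Asymptotic integration of the radial equation gives $c_0>0$ such that, as $r\to\infty$,
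\begin{equation}\label{eq:w}
w=c_0K+O(e^{-(1+\mu)r}),\qquad w'=-c_0\Upsilon+O(e^{-(1+\mu)r}).
\end{equation}

\subsection{Definitions and basic properties}
A {\em network} $(\mathscr V,\mathscr E)$ in $\R^d$ is a finite graph whose vertices are distinct points and whose edges are segments.

\begin{definition}
A network is {\em embedded} if two edges meet at most at a common end. It is {\em admissible} if, in addition, edges with a common end form an angle larger than $\pi/3$.
\end{definition}

We move the vertices by means of configurations $x\in(\R^d)^{\mathscr V}$, the original one being $x^0$. For $e=[p,q]$ we write $x_e:=x_q-x_p$ and $L_e(x):=|x_e|$; when no argument is given, $L_e$ and its derivatives are taken at $x^0$. Weights $(a_e)_{e\in\mathscr E}$ are {\em balanced} if $\sum a_e\,dL_e=0$, that is, if $\sum_qa_{[p,q]}\frac{q-p}{|q-p|}=0$ at each vertex $p$.

Let $\ell$ be large, and consider weights with $c\,\ell^{-3}\leq|a_e|\leq1$ for a fixed $c>0$. Define $\ell_e\geq\ell$ and $\lambda_e$ by
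\[
\Upsilon(\ell_e)=|a_e|\,\Upsilon(\ell),\qquad \lambda_e:=L_e/\ell_e .
\]
By \eqref{eq:ups}, $\ell_e=\ell-\ln|a_e|+o(1)$. The {\em energy} of the network is
\[
W_\ell(x):=-\frac1{\Upsilon(\ell)}\sum_{e\in\mathscr E}\sgn(a_e)\,\lambda_e\,K\big(L_e(x)/\lambda_e\big).
\]
For $x=x^0+O(1/\ell)$ and $j=1,2,3$, the derivatives of order $j$ of the term indexed by $e$ are $O(|a_e|\ell^{j-1})$. At $x^0$,
\begin{equation}\label{eq:hess}
dW_\ell=\sum_ea_e\,dL_e,\qquad D^2W_\ell=\sum_ea_e\Big(D^2L_e-k(\ell_e)\frac{(dL_e)^2}{L_e}\Big).
\end{equation}
Here $D^2L_e(v,v)=|v_e^\perp|^2/L_e$, where $v_e^\perp$ is the component of $v_e$ normal to $e$.

A {\em Killing field} is a map $y\mapsto Ay+b$ with $A$ skew. Since $W_\ell$ is invariant under isometries, the restrictions of Killing fields to a critical configuration lie in the kernel of the Hessian.

\subsection{The wheel}
Let $n\geq7$, $\xi:=e^{2i\pi/n}$ and $\beta:=2\sin(\pi/n)<1$. The {\em wheel} lies in a plane of $\R^d$, identified with ${\bf C}$. It has outer edges $[\xi^j,\xi^{j+1}]$ of weight $-1$, inner edges $[\xi^j/2,\xi^{j+1}/2]$ of weight $1$, and spokes $[\xi^j/2,\xi^j]$ of weight $\beta$. It is balanced. It is admissible since its smallest angle is $\pi/2-\pi/n$. We allow the outer edges to be subdivided at finitely many fixed points, each piece keeping the weight $-1$.

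\begin{lemma}\label{le:wheel}
For a wheel, subdivided or not, the Hessian $D^2W_\ell(x^0)$ is invertible on the orthogonal complement of the Killing fields of $\R^d$ when $\ell$ is large, and its inverse is bounded as $\ell\to\infty$.
\end{lemma}

\begin{proof}
Assume first that there is no subdivision. By \eqref{eq:hess}, the displacements in the plane and those in each of $d-2$ orthogonal normal directions decouple.

{\em Normal displacements.} The form is $\sum a_ev_e^2/L_e$, which does not depend on $\ell$. On the $j$-th Fourier mode its matrix is
\[
\beta\begin{pmatrix}2-t&-2\\-2&2+2t\end{pmatrix},\qquad t:=\frac{\sin^2(\pi j/n)}{\sin^2(\pi/n)},
\]
with determinant $2\beta^2t(1-t)$. This vanishes only for $j\equiv0,\pm1$, so the kernel has dimension $3$. It therefore consists of the affine functions, which are the normal components of Killing fields.

{\em Planar displacements.} Write $v_e=(\varepsilon_e+i\vartheta_e)\,x^0_e$. The form is $A_\ell-k(\ell)B$, where
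\[
B:=\sum_ea_eL_e\varepsilon_e^2,\qquad
\lim_{\ell\to\infty}A_\ell=A:=\sum_ea_eL_e\vartheta_e^2+\frac{\beta\ln\beta}{2}\sum_{\text{spokes}}\varepsilon_e^2 .
\]
Killing fields lie in the kernels of all these forms, and we work modulo them. Since $k(\ell)\to\infty$, taking a Schur complement shows that it suffices to prove that $A$ is nondegenerate on $\ker B$.

We have $v\in\ker B$ if and only if the weights $a_e\varepsilon_e$ are balanced. The wheel is connected and three pairwise non parallel edges meet at each vertex, so balanced weights are unique up to a factor. Hence $\varepsilon_e$ is a constant $\varepsilon$, and $v=\varepsilon x^0+v'$ where all $\varepsilon_e(v')$ vanish. Then
\[
A(v)=A(v')+\tfrac n2\,\varepsilon^2\beta\ln\beta ,\qquad \ln\beta\neq0.
\]
Let $\vartheta_j$, $\vartheta_j^{\rm out}$, $\vartheta_j^{\rm in}$ be the values of $\vartheta_e(v')$ on the $j$-th spoke, outer edge and inner edge. The sum of the $v'_e$ around a trapezoid is zero, which reads
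\[
\xi^j\vartheta_j-\xi^{j+1}\vartheta_{j+1}+(\xi^{j+1}-\xi^j)(2\vartheta_j^{\rm out}-\vartheta_j^{\rm in})=0 .
\]
Thus $\vartheta_j=\vartheta_{j+1}=2\vartheta_j^{\rm out}-\vartheta_j^{\rm in}$. After subtracting a rotation, all $\vartheta_j$ vanish and $\vartheta_j^{\rm in}=2\vartheta_j^{\rm out}$. Then $A(v')=\beta\sum_j(\vartheta_j^{\rm out})^2$, which is positive unless $v'$ is a translation. So $A$ is nondegenerate on $\ker B$.

{\em Subdivision.} Along a subdivided edge, write $v$ as an affine function plus a function $\tilde v$ vanishing at both ends. The two parts are orthogonal for the Hessian, because the increments of $\tilde v$ add up to zero. The affine part gives the form just studied. The other gives $\sum(k(\ell)|\tilde v_e^\parallel|^2-|\tilde v_e^\perp|^2)/L_e$, summed over the pieces, which has bounded inverse.
\end{proof}

The condition $\ln\beta\neq0$ is the closability condition of \cite[Example 4.1]{AMPW}.

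\section{Networks with prescribed symmetry}\label{se:sym}

We fix a finite group $G\subset O(d)$. Let $\mathfrak k$ be the space of Killing fields of $\R^d$ which commute with $G$. Let $\mathcal C$ be a {\em chamber}, that is, a component of the complement of the mirrors of $G$; if $G$ has no reflection, then $\mathcal C=\R^d$. It is an open convex set. Let $H$ be its stabilizer, which contains no reflection.

We use the following standard facts \cite[Chapter 1]{Hu}. The reflections in the walls of $\mathcal C$ generate a group which is transitive on chambers; hence, together with $H$, they generate $G$. If $\sigma$ is the reflection in a wall, its mirror is the only one separating $\mathcal C$ from $\sigma\mathcal C$.

\subsection{The skeleton}
Take a connected $H$-invariant network contained in $\mathcal C$, whose edges we call {\em ordinary}. Add a {\em mirror edge} $[c,\sigma c]$ for each of its vertices $c$ and each wall reflection $\sigma$, and take all images under $G$. The result is a connected network, which we call a {\em skeleton}.

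\begin{lemma}\label{le:skel}
There is an embedded skeleton such that $G$ acts freely on its vertices and each ordinary edge joins two different orbits. If $d\geq3$, we can also require that:
\begin{enumerate}
\item[(a)] there are $d+1$ orbits of vertices, and the ordinary edges at each vertex span $\R^d$;
\item[(b)] if vectors $b_c$, indexed by the vertices in $\mathcal C$, satisfy $\langle b_c-b_{c'},c-c'\rangle=0$ on all ordinary edges in $\mathcal C$, then they are the values of a Killing field.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d=2$. If $G$ contains a reflection, then $H$ is trivial and we start from a single point of $\mathcal C$. Otherwise $G$ is a group of rotations, and we take a regular polygon with $3|G|$ sides centered at $0$.

Let $d\geq3$. Take $c_0,\dots,c_d\in\mathcal C$ and join $hc_i$ to $h'c_j$ whenever $i\neq j$ and $h,h'\in H$. We show that a generic choice, meaning one outside a null set, works. Generically the $G$-orbits of the $c_i$ are free and distinct, and any $d+1$ vertices in $\mathcal C$ from distinct orbits are affinely independent. This gives (a). In (b), the $b_c$ agree with a Killing field on each such simplex, and two simplices with $d$ common vertices give the same field. This proves (b).

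It is enough to check embeddedness in $\overline{\mathcal C}$, which meets only the edges having an end in $\mathcal C$. If $h\in H$ and $h\neq1$, then $h-1$ has rank at least $2$. Its image is not contained in the span of two wall normals. Otherwise it would equal that span, and the fixed space of $h$ would lie in a mirror, whereas $h$ fixes the barycenter of $Hc_0$, which is in $\mathcal C$. So, generically, the difference of two distinct vertices in $\mathcal C$ never lies in the span of two wall normals. Hence mirror edges issued from distinct vertices in $\mathcal C$ are disjoint and contain no further vertex. No vertex is interior to an ordinary edge either, since one end of that edge can be moved independently of the other two points.

Now let $e=[a,b]$ be ordinary and let $e'$ be another edge. Suppose that the orbit of one end of $e$, say $b$, contains no end of $e'$. Generically $b$ lies outside the affine span of $a$ and $e'$, which has dimension at most $2$, and so $e\cap e'\subset\{a\}$. In the remaining case $e'=[ha,h'b]$ with $(h,h')\neq(1,1)$, and an interior intersection means that
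\[
\big((1-s)-(1-t)h\big)a+(s-th')\,b=0
\]
for some $s,t\in(0,1)$. As a linear system in $(a,b)$, this has rank $d\geq3$ if $s\neq t$, and rank at least $2$ if $s=t$. The bad pairs $(a,b)$ therefore form a semialgebraic set of dimension at most $2d-1$.
\end{proof}

\subsection{Wheels and bars}
All choices below are made for one vertex or edge in each orbit, and then transported by $G$.

Through each vertex $c$ of the skeleton choose an affine $2$-plane $P_c$ such that:
\begin{enumerate}
\item[(P.1)] the unit directions $\omega$ of the edges leaving $c$ have nonzero projections on the direction of $P_c$, and the normalized projections $\hat\omega$ are distinct;
\item[(P.2)] for the mirror $\mathcal M$ of each wall of $\mathcal C$, the lines $P_c\cap\mathcal M$, $c\in\mathcal C$, affinely span $\mathcal M$.
\end{enumerate}
This is automatic if $d=2$. If $d\geq3$, generic planes will do: for (P.2), note that $d+1$ of the planes are chosen independently and that each can be made to pass through any given point of $\mathcal M$.

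Put in $P_c$ a wheel with $n$ sides, centered at $c$ and scaled by a factor $\rho>0$. Turn it so that no side is orthogonal to any of the directions $\omega$. For each $\omega$, take the outer vertex closest to $c+\rho\hat\omega$, and mark the midpoints $y_1,y_2$ of the two adjacent outer sides. The outer normals of these sides in $P_c$, and the vectors $(y_i-c)/\rho$, equal $\hat\omega+O(1/n)$. So for all large $n$, independently of $\rho$:
\begin{itemize}
\item $\omega$ has positive scalar product with these two normals, and $|\langle\omega,\tau\rangle|<1/4$ if $\tau$ is a unit vector along one of the two sides;
\item the closed rays $y_i+\R_+\omega$, for all $\omega$ and $i=1,2$, are pairwise disjoint.
\end{itemize}
Indeed, rays with different $\omega$ have disjoint projections on $P_c$, and $y_1-y_2$ is not parallel to $\omega$. We fix such an $n$, {\em which may be as large as we wish}.

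We replace each edge of the skeleton by two {\em reference bars}. For a mirror edge $[c,\sigma c]$ these are the parallel segments $[y_i,\sigma y_i]$. For an ordinary edge, we match the two marked points at one end with the two at the other end so as to minimize the total length. For small $\rho$ no three of these four points are collinear, so the two bars are disjoint by the triangle inequality.

As $\rho\to0$, the direction of each bar tends to that of its edge. Disjoint closed rays with distinct directions stay disjoint when their directions are slightly changed, and the skeleton is embedded. Hence, for small $\rho$, the wheels and the reference bars form an admissible network, the outer edges being subdivided at the ends of the bars.

Let $T$ be the space of $G$-equivariant families $v=(v_c)$, where $v_c:P_c\to\R^d$ is the restriction of a Killing field. These are the infinitesimal motions in which each wheel moves rigidly. The planes $P_c$, $c\in\mathcal C$, affinely span $\R^d$, so $\mathfrak k$ is a subspace of $T$.

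We now let the ends of each reference bar slide along the sides which carry them, and we attach to the bar a real polynomial $D$ and a $T^*$-valued polynomial $q$. For an ordinary bar $[y,y']$ between the wheels at $c$ and $c'$, with sides of unit directions $\tau,\tau'$, put $y_s:=y+s\tau$, $y'_t:=y'+t\tau'$ and
\[
D(s,t):=|y_s-y'_t|^2,\qquad q(s,t)(v):=\langle v_c(y_s)-v_{c'}(y'_t),\,y_s-y'_t\rangle .
\]
By skew symmetry, $q$ is affine in $s$ for fixed $t$. For a mirror bar $[y,\sigma y]$, let $\nu$ be the unit normal to the mirror pointing towards $c$, and put
\[
D(s):=2\langle y_s,\nu\rangle,\qquad q(s)(v):=2\langle v_c(y_s),\nu\rangle .
\]
Since $\langle\tau,\nu\rangle\neq0$, this $D$ has exactly one zero. In both cases, if $L$ is the length of the displaced bar $[y_s,y'_t]$ or $[y_s,\sigma y_s]$ and $dL\in T^*$ is its variation, then
\begin{equation}\label{eq:pair}
\big(dL,\ (dL)^2/L\big)\quad\text{is a positive multiple of}\quad(Dq,\ q^2).
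\end{equation}

\begin{lemma}\label{le:rigid}
Let $\rho$ be small. As we run through all reference bars and all complex zeros of their polynomials $D$, the values of $q$ span the complexification of $(T/\mathfrak k)^*$.
\end{lemma}

\begin{proof}
All values of $q$ vanish on $\mathfrak k$. Conversely, let $v\in T\otimes{\bf C}$ be annihilated by the values in question. For an ordinary bar and small real $t$, the point $y'_t$ is not on the line $y+\R\tau$, so $D(\cdot,t)$ has two distinct complex roots. The affine function $q(\cdot,t)(v)$ vanishes at both, hence $q(v)\equiv0$. For a mirror bar, the zero of $D$ is real. The resulting conditions on $v$ are real, so we may assume that $v$ is real.

For $c\in\mathcal C$ write $v_c(y)=b_c+B_c(y-c)$. The equations $q=\partial_sq=\partial_tq=0$ at $(0,0)$, for the ordinary bars in $\mathcal C$, form a linear system for the $(b_c,B_c)$, on which we impose no equivariance for the moment. For each of the finitely many possible matchings, this system depends continuously on $\rho\geq0$. At $\rho=0$ it reads
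\[
\langle b_c-b_{c'},c-c'\rangle=0,\qquad\langle B_c\tau,c-c'\rangle+\langle b_c-b_{c'},\tau\rangle=0,
\]
for each oriented ordinary edge $[c,c']$ and for two vectors $\tau$ spanning the direction of $P_c$.

If $d\geq3$, Lemma~\ref{le:skel}(b) allows us to subtract a Killing field so that all $b_c$ vanish. Then the image of $B_c$ is orthogonal to all ordinary edges at $c$, so $B_c=0$. If $d=2$, for a given edge we subtract a Killing field so that $b_c=b_{c'}=0$. Then $B_c$ and $B_{c'}$ are singular skew $2\times2$ matrices and vanish, and we conclude by connectedness. Thus at $\rho=0$ each solution is given by a single Killing field. Killing fields are solutions for every $\rho$, and the rank is lower semicontinuous, so the same is true for small $\rho$.

Hence there is a Killing field $X$ with $v_c=X|_{P_c}$ for all $c\in\mathcal C$. By equivariance of $v$, it commutes with $H$. Let $\mathcal M=\nu^\perp$ be the mirror of a wall. The two mirror bars from the wheel at $c$ through $\mathcal M$ give $\langle X,\nu\rangle=0$ at the points where the lines of two adjacent sides meet $\mathcal M$. These points are distinct, since the common vertex is not on $\mathcal M$, so they span $P_c\cap\mathcal M$. By (P.2), $X$ is tangent to $\mathcal M$, and therefore commutes with the reflection in $\mathcal M$. Thus $X\in\mathfrak k$ and $v=X$.
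\end{proof}

We fix $\rho$ from now on.

\begin{lemma}\label{le:bars}
One can replace each reference bar by a nonempty finite family of displaced bars $b$, with weights $\alpha_b\neq0$, in a $G$-invariant way, so that the network remains admissible, $\sum_b\alpha_b\,dL_b=0$ on $T$, and
\[
Q:=\sum_b\alpha_b\,(dL_b)^2/L_b
\]
is nondegenerate on $T/\mathfrak k$.
\end{lemma}

\begin{proof}
Bars in the same orbit define the same form $dL_b$ on $T$, so we may argue with one reference bar in each orbit.

Near a mirror bar consider the disjoint bars $[y_s,\sigma y_s]$, with $s$ small. Near an ordinary bar consider the bars $[y_s,y'_t]$ with $t=e^s-1$ and $s$ small. They are disjoint if the lines of the two sides are skew. If these lines are coplanar, they are disjoint once $\tau$ and $\tau'$ are oriented towards the same side of the reference bar. Using finitely many bars of these families preserves admissibility.

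In each family select finitely many bars whose pairs \eqref{eq:pair} have the same linear span as those of the whole family, and then one extra bar. A polynomial which vanishes on an arc of $t=e^s-1$ vanishes identically. So the complex span of the selected pairs contains $(Dq,q^2)$ for all complex values of the parameters. In particular it contains $(0,q^2)$ at each zero of $D$.

Let $\mathcal A$ be the real vector space of weights on the selected bars such that $\sum\alpha_b\,dL_b=0$. By Lemma~\ref{le:rigid}, some $\alpha\in\mathcal A\otimes{\bf C}$ gives $Q=q_1^2+\dots+q_r^2$, where the $q_i$ form a basis of the complexification of $(T/\mathfrak k)^*$. Hence the determinant of $Q$ on $T/\mathfrak k$ is a nonzero polynomial on $\mathcal A$. The weight of an extra bar is not identically zero on $\mathcal A$, since its $dL$ is a combination of the others. Choose $\alpha\in\mathcal A$ for which the determinant and the weights of the extra bars are nonzero, and discard the bars of weight zero.
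\end{proof}

\subsection{A nondegenerate equilibrium}
Let $(\mathscr V,\mathscr E)$ be the network formed by the wheels and the bars of Lemma~\ref{le:bars}. It is independent of $\ell$, connected, admissible and $G$-invariant. Each vertex has degree $3$, the vertices affinely span $\R^d$, and $G$ permutes the wheels freely. The wheels keep their weights, and the bars receive the weights $a_b:=\ell^{-3}\alpha_b$.

Let $\mathcal X$ be the space of configurations such that $x_{gp}=gx_p$ for all $g\in G$. For $x\in\mathcal X$, put $\mathfrak kx:=\{(X(x_p))_p:X\in\mathfrak k\}\subset\mathcal X$.

\begin{proposition}\label{pr:net}
For large $\ell$, the energy $W_\ell$ has a critical point $x^\ell=x^0+O(\ell^{-3})$ in $\mathcal X$. Its Hessian $\mathcal H_\ell$ is invertible on the orthogonal complement $S_\ell$ of $\mathfrak kx^\ell$ in $\mathcal X$, and $\|\mathcal H_\ell^{-1}\|=O(\ell^2)$.
\end{proposition}

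\begin{proof}
View $T$ as a subspace of $\mathcal X$, and let $Y$ be its orthogonal complement. Extend each $v_c$ to a Killing field $\hat v_c$, linearly in $v\in T$ and equivariantly. To $(y,v)\in Y\times T$ associate the configuration obtained from $x^0+y$ by applying the isometry $\exp\hat v_c$ to the wheel at $c$. This is a chart of $\mathcal X$ near $x^0$, independent of $\ell$, in which
\[
W_\ell=W^0(y)+\ell^{-3}W^1(y,v).
\]
Here $W^0$ comes from the wheels and $W^1$ from the bars. Their derivatives of order $j=1,2,3$ are $O(\ell^{j-1})$ in the ball of radius $1/\ell$. We have $dW^0(0)=0$, and $D^2W^0(0)$ has bounded inverse by Lemma~\ref{le:wheel}. By \eqref{eq:hess} and Lemma~\ref{le:bars},
\[
\partial_vW^1(0)=0,\qquad\partial_v^2W^1(0)=-\ell\,Q+O(\ln\ell).
\]
Restrict $v$ to a complement $T'$ of $\mathfrak k$ in $T$, and put $\Phi:=(\partial_yW_\ell,\ \ell^2\partial_vW_\ell)$ on $Y\times T'$. Then
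\[
\Phi(0)=O(\ell^{-3}),\qquad D\Phi(0)=\begin{pmatrix}D^2W^0(0)&0\\O(1)&-Q\end{pmatrix}+o(1),\qquad D^2\Phi=O(\ell^2).
\]
So $D\Phi(0)$ has bounded inverse. By the contraction principle $\Phi$ has a zero of size $O(\ell^{-3})$, at which $D\Phi=D\Phi(0)+O(1/\ell)$ still has bounded inverse. This zero $x^\ell$ is a critical point of $W_\ell$ on the slice $Y\times T'$, with inverse Hessian $O(\ell^2)$.

The tangent space of the slice is a complement of $\mathfrak kx^\ell$, uniformly in $\ell$, and $W_\ell$ is invariant under the flows of $\mathfrak k$. Hence $x^\ell$ is critical in $\mathcal X$, the Hessian vanishes on $\mathfrak kx^\ell$, and the bound transfers to $S_\ell$.
\end{proof}

Note that at a point of $\mathcal X$ the full gradient of $W_\ell$ belongs to $\mathcal X$, by invariance.

\section{Construction of approximate solutions}\label{se:app}

We now assume condition (i) of Theorem~\ref{th:main}. It is used only in the next lemma.

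\begin{lemma}
There are signs $(\eta_p)_{p\in\mathscr V}$ such that $\eta_{gp}=\chi(g)\eta_p$ for all $g\in G$, and $\eta_p=\eta_q$ whenever $a_{[p,q]}>0$.
\end{lemma}

\begin{proof}
Delete the edges of negative weight. The bars end at distinct interior points of outer sides. So each remaining component is an inner polygon with its spokes, a single bar, or a single vertex. Its stabilizer is trivial, except for a mirror bar, whose stabilizer is generated by a reflection. Thus $\chi$ is trivial on all stabilizers. Give the sign $+1$ to one component in each orbit and extend by equivariance.
\end{proof}

Put $\kappa:=\ell^{11}$. Choose integers $m_e$, $e\in\mathscr E$, such that:
\begin{enumerate}
\item[(M.1)] $|m_e-\kappa\lambda_e|\leq\ell$;
\item[(M.2)] $(-1)^{m_e}=\eta_p\eta_q$ if $e=[p,q]$ has negative weight;
\item[(M.3)] $m_e=m_{e'}$ if and only if $e$ and $e'$ are in the same $G$-orbit.
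\end{enumerate}
The $m_e$ are of order $\ell^{10}$. There are at least $3n$ orbits of edges, so for large $\ell$ there are at least $c\,\ell^{3n}$ such choices, with $c>0$. All estimates below are uniform in this choice.

Let $x:=x^\ell+v$ with $v\in S_\ell$. Along each edge $e=[p,q]$ we place the points
\[
z_{e,j}:=\kappa\Big(x_p+\frac j{m_e}\,x_e\Big)+\zeta_{e,j}\in\R^d\subset\R^N,\qquad j=0,\dots,m_e,
\]
where $\zeta_{e,0}=\zeta_{e,m_e}=0$. We give them the signs $(\sgn a_e)^j\eta_p$, which is consistent at $j=m_e$ by (M.2). The points are indexed by the vertices of the subdivided graph, on which $G$ acts, and we require $\zeta$ to be equivariant. We also require
\begin{equation}\label{eq:dom}
|v|\leq\ell^{-5},\qquad\max|\zeta_{e,j}|\leq e^{-\gamma_0\ell},
\end{equation}
where $\gamma_0>0$ will be fixed later. The set $Z$ of these points is $G$-invariant, has $O(\ell^{10})$ elements, and its signs satisfy $\eta_{gz}=\chi(g)\eta_z$.

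Consecutive points along $e$ are at distance $\ell_e+o(1)$, which lies between $\ell-1$ and $\ell+O(\ln\ell)$. Moreover, there is $\delta>0$, depending only on the network, such that for large $\ell$
\begin{equation}\label{eq:gap}
\text{non consecutive points of $Z$ are at distance at least }(1+\delta)\ell .
\end{equation}
This is clear for points on the same edge or on disjoint edges. For edges meeting at an angle $\varphi>\pi/3$, use that points at distances $r,r'$ from the common end are at distance at least $2\sqrt{rr'}\sin(\varphi/2)$.

The approximate solution is
\[
U:=\sum_{z\in Z}\eta_zw_z,\qquad w_z:=w(\cdot-z).
\]

\section{Linear analysis}\label{se:lin}

In this section and the next, $Z\subset\R^N$ is any finite set of at least two points, at mutual distances at least $\ell-1$, with any signs. Constants do not depend on $Z$ or on $\ell$.

Fix $\theta<1$ such that $1+\gamma:=\theta(1+\mu/2)>1$. Let $d_1(x)\leq d_2(x)$ be the two smallest of the distances $|x-z|$, $z\in Z$. These functions are $1$-Lipschitz, and $d_1+d_2\geq\ell-1$. A ball of radius $r\geq1$ contains $O(r^N)$ points of $Z$. So, if $z$ is a point of $Z$ closest to $x$,
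\begin{equation}\label{eq:tail}
\sum_{y\neq z}w_y(x)\leq Ce^{-\theta d_2(x)},\qquad|U(x)|\leq Ce^{-\theta d_1(x)} .
\end{equation}
Fix a smooth radial function $\psi\geq0$ supported in the unit ball, with $\int\psi\,(\partial_1w)^2=c_0^2$, and put $\Xi_z:=-\eta_z(\psi\nabla w)(\cdot-z)$. For continuous functions $\phi$ and for $F\in(\R^N)^Z$ we use the norms
\[
\|\phi\|_*:=\sup e^{\theta d_2}|\phi|,\qquad\|F\|_*:=\max_ze^{\theta d_2(z)}|F_z| .
\]
Since $\int Ke^{\theta|x|}<\infty$, we have $\|K*\phi\|_*\leq C\|\phi\|_*$.

\begin{proposition}\label{pr:lin}
For large $\ell$ and $\|h\|_*<\infty$, the problem
\[
\Delta\phi-\phi+f'(U)\phi=h+\sum_z\langle F_z,\Xi_z\rangle,\qquad\int\phi\,\Xi_z=0\quad(z\in Z),
\]
has a unique solution $(\phi,F)$ with $\|\phi\|_*<\infty$, and $\|\phi\|_*+\|F\|_*\leq C\|h\|_*$.
\end{proposition}

\begin{proof}
The equation can be written
\begin{equation}\label{eq:conv}
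\phi=K*\Big(f'(U)\phi-h-\sum_z\langle F_z,\Xi_z\rangle\Big).
\end{equation}
Since $f'(U)$ tends to $0$ at infinity, the problem is a compact perturbation of the identity in $(\phi,F)$. By the Fredholm alternative it suffices to prove the estimate. If the estimate fails, there is a sequence with $\ell\to\infty$, $\|\phi\|_*+\|F\|_*=1$ and $\|h\|_*\to0$.

Pick any point $z\in Z$ for each term of the sequence. The functions $e^{\theta d_2(z)}\phi(z+\cdot)$ are bounded by $e^{\theta|x|}$. Along a subsequence they converge locally uniformly to some $\phi_\infty$, and $e^{\theta d_2(z)}F_z\to F_\infty$, with
\[
(\Delta-1+f'(w))\phi_\infty=\pm\langle F_\infty,\psi\nabla w\rangle,\qquad\int\phi_\infty\,\psi\nabla w=0 .
\]
Testing against $\nabla w=O(e^{-|x|})$ gives $F_\infty=0$. Then $\phi_\infty=K*(f'(w)\phi_\infty)$ with $f'(w)=O(e^{-\mu|x|})$, and finitely many iterations show that $\phi_\infty$ is bounded. By (H.2) and the orthogonality conditions, $\phi_\infty=0$.

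As the points $z$ were arbitrary, $\|F\|_*\to0$, and $e^{\theta d_2}\phi\to0$ uniformly on $\{d_1\leq R\}$ for each $R$. Since $|f'(U)|\leq Ce^{-\mu\theta d_1}$, it follows that $\|f'(U)\phi\|_*\to0$. Now \eqref{eq:conv} gives $\|\phi\|_*\to0$, a contradiction.
\end{proof}

\section{Perturbation of the approximate solution and projection of the error}\label{se:proj}

\begin{proposition}\label{pr:red}
For large $\ell$ there are $u=U+\phi$ and $F$, with $\|\phi\|_*+\|F\|_*\leq C$, such that
\begin{equation}\label{eq:red}
\Delta u-u+f(u)=\sum_z\langle F_z,\Xi_z\rangle .
\end{equation}
The $F_z$ depend continuously on the points of $Z$. If $g\in O(N)$ preserves $Z$ and $\eta_{gz}=\epsilon\,\eta_z$ for all $z$, with $\epsilon=\pm1$, then $u\circ g=\epsilon u$ and $F_{gz}=gF_z$. Moreover,
\begin{equation}\label{eq:force}
F_z=\sum_{y\neq z}\eta_y\eta_z\,\Upsilon(|y-z|)\frac{y-z}{|y-z|}+O(e^{-(1+\gamma)\ell}),
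\end{equation}
and, for every Killing field $X$ of $\R^N$,
\begin{equation}\label{eq:poho}
\Big|\sum_z\langle F_z,X(z)\rangle\Big|\leq Ce^{-\theta\ell}\sum_z|F_z|\sup_{B(z,1)}|X| .
\end{equation}
\end{proposition}

\begin{proof}
{\em Existence.} We apply Proposition~\ref{pr:lin} with
\[
-h=\Big(f(U)-\sum_z\eta_zf(w_z)\Big)+\big(f(U+\phi)-f(U)-f'(U)\phi\big).
\]
The first term has bounded norm by \eqref{eq:tail}. On a ball $\|\phi\|_*\leq C_1$ we have $|\phi|=O(e^{-\theta\ell/2})$, so the second term is Lipschitz in $\phi$ with constant $O(e^{-\mu\theta\ell/2})$. For a large fixed $C_1$ we obtain a contraction of this ball, whose fixed point lies in the ball of half the radius. The contraction depends continuously on $Z$, and the norms attached to nearby sets $Z$ are equivalent with constants close to $1$. This gives continuity. Equivariance follows from uniqueness.

{\em Expansion.} Put $R:=f(u)-\sum_y\eta_yf(w_y)$ and $R_z:=R-f'(w_z)(u-\eta_zw_z)$. The left side of \eqref{eq:red} is $(\Delta-1)\phi+R$. We test against $\nabla w_z$, using $(\Delta-1)\nabla w_z=-f'(w_z)\nabla w_z$ and $|F_y|\leq Ce^{-\theta\ell}$. This gives
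\begin{equation}\label{eq:test}
-c_0^2\eta_zF_z=\sum_{y\neq z}\eta_y\int w_y\,\nabla\big(f(w_z)\big)+\int R_z\nabla w_z+O(e^{-2\theta\ell}).
\end{equation}
Let $t:=|x-z|$. Where $t=d_1$, we have $|u-\eta_zw_z|\leq Ce^{-\theta d_2}$, hence $|R_z|\leq Ce^{-(1+\mu)\theta d_2}$. Elsewhere $t\geq d_2$, and
\[
|R_z|\leq Ce^{-\theta(\mu d_1+d_2)}+Ce^{-\mu t-\theta d_1}\leq Ce^{-\theta(d_1+\mu d_2)} .
\]
In both cases $|R_z|e^{-\theta t}\leq Ce^{-\theta(d_1+d_2+\mu d_2)}\leq Ce^{-(1+\gamma)\ell}$. Since $|\nabla w_z|\leq Ce^{-t}$ and $\theta<1$, the integral of $R_z\nabla w_z$ is $O(e^{-(1+\gamma)\ell})$.

By \eqref{eq:w}, the function $e^{(1+\mu/2)|x|}(w-c_0K)$ is integrable, and $\nabla(f(w))=O(e^{-(1+\mu)|x|})$. Since $K*f(w)=w$, we obtain
\[
\int w_y\,\nabla\big(f(w_z)\big)=\big(w*\nabla(f(w))\big)(y-z)=c_0\nabla w(y-z)+O(e^{-(1+\mu/2)|y-z|}).
\]
Inserting this in \eqref{eq:test} and using \eqref{eq:w} proves \eqref{eq:force}.

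{\em Pohozaev identity.} Both $u$ and $\nabla u$ decay exponentially, and the energy is invariant under isometries. So the left side of \eqref{eq:red} is orthogonal to $\langle X,\nabla u\rangle$. As $w$ is radial, $\langle X,\nabla w_z\rangle=\langle X(z),\nabla w_z\rangle$, and
\[
\int\langle F_z,\Xi_z\rangle\,\langle X,\nabla(\eta_zw_z)\rangle=-c_0^2\,\langle F_z,X(z)\rangle .
\]
On $B(z,1)$ we have $u-\eta_zw_z=O(e^{-\theta\ell})$. Integrating its contribution by parts, with $\operatorname{div}X=0$, gives \eqref{eq:poho}.
\end{proof}

\section{The existence of solutions with prescribed symmetry group}\label{se:ex1}

\subsection{Solving the reduced problem}
We return to the sets $Z$ of section~\ref{se:app}.

\begin{proposition}\label{pr:sol}
Let $\gamma_0>0$ be small. For large $\ell$ and every choice of $(m_e)$ satisfying {\rm (M.1)--(M.3)}, there is $(v,\zeta)$ satisfying \eqref{eq:dom} for which all $F_z$ vanish.
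\end{proposition}

\begin{proof}
By Proposition~\ref{pr:red}, the family $\hat F:=F/\Upsilon(\ell)$ is $G$-equivariant. It takes values in $\R^d$, since $O(N-d)$ fixes every point of $Z$. Put
\[
{\bf f}(y):=\frac{\Upsilon(|y|)}{\Upsilon(\ell)}\,\frac y{|y|},
\]
whose first two derivatives are bounded for $|y|\geq\ell-1$. Take $2\gamma_0<\min(\gamma,\delta)$. By \eqref{eq:gap} and \eqref{eq:force}, up to an error $O(e^{-2\gamma_0\ell})$, the vector $\hat F_z$ is the sum of $\eta_y\eta_z{\bf f}(y-z)$ over the points $y$ consecutive to $z$.

At an interior point of an edge, the terms of order zero in $\zeta$ cancel, and
\[
\hat F_{e,j}=M_e(\zeta_{e,j+1}-2\zeta_{e,j}+\zeta_{e,j-1})+O(e^{-2\gamma_0\ell}),\qquad M_e:=\sgn(a_e)\,D{\bf f}(\kappa x_e/m_e).
\]
Up to sign, the eigenvalues of $M_e$ are $\Upsilon'(s)/\Upsilon(\ell)$ and $\Upsilon(s)/(s\Upsilon(\ell))$ with $s=\ell_e+o(1)$. So $M_e^{-1}=O(\ell^4)$. The second difference operator with zero boundary values has an inverse of norm at most $m_e^2$ for the maximum norm. Hence the interior forces satisfy
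\[
\hat F_{\rm int}=\mathcal L\zeta+O(e^{-2\gamma_0\ell}),\qquad\|\mathcal L^{-1}\|=O(\ell^{24}),
\]
where $\mathcal L$ commutes with $G$ and depends continuously on $v$.

By (M.1), $\kappa x_e/m_e=x_e/\lambda_e+O(\ell^{-8})$. So the forces at the points $\kappa x_p$, $p\in\mathscr V$, satisfy
\[
\hat F_{\mathscr V}=-\nabla W_\ell(x^\ell+v)+O(\ell^{-8})=-\mathcal H_\ell v+O(\ell^{-8}),
\]
where we used $D^3W_\ell=O(\ell^2)$ and $|v|\leq\ell^{-5}$.

Let $\Pi$ be the orthogonal projection of $\mathcal X$ onto $S_\ell$. The continuous map
\[
(v,\zeta)\longmapsto\big(v+\mathcal H_\ell^{-1}\Pi\hat F_{\mathscr V},\ \zeta-\mathcal L^{-1}\hat F_{\rm int}\big)
\]
has components of size $O(\ell^{-6})$ and $O(\ell^{24}e^{-2\gamma_0\ell})$. It therefore sends the compact convex set of equivariant pairs satisfying \eqref{eq:dom} into itself. By Brouwer's theorem it has a fixed point, at which $\hat F_{\rm int}=0$ and $\hat F_{\mathscr V}\in\mathfrak kx^\ell$.

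Write $\hat F_p=Ax^\ell_p+b$ with $A$ skew. Since $x^\ell\to x^0$ and the vertices affinely span $\R^d$, we have $|A|+|b|\leq C|\hat F_{\mathscr V}|$. Extend $A$ by zero to $\R^N$ and apply \eqref{eq:poho} to $X(y):=Ay/\kappa+b$. As $X(\kappa x_p)=\hat F_p+O(\ell^{-5}|A|)$, we get $|\hat F_{\mathscr V}|^2\leq C\ell^{-5}|\hat F_{\mathscr V}|^2$. Hence $\hat F_{\mathscr V}=0$.
\end{proof}

The resulting function $u$ solves \eqref{eq:nls}, is invariant under $O(N-d)$, and satisfies $u\circ g=\chi(g)u$ for $g\in G$. By \eqref{eq:tail} and elliptic estimates, $|u|+|\nabla u|\leq Ce^{-\theta d_1}$. So $u$ is a bound state and
\begin{equation}\label{eq:en}
\mathcal E(u)\leq C\ell^{10}.
\end{equation}

\subsection{The full symmetry group}

\begin{lemma}\label{le:exact}
For large $\ell$, these solutions satisfy $\Sym(u)=G\times O(N-d)$. For given $\ell$, the number of choices of $(m_e)$ leading to the same congruence class is bounded independently of $\ell$.
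\end{lemma}

\begin{proof}
The set $\{|u|\geq w(0)/2\}$ contains $Z$ and lies within a fixed distance $R$ of $Z$. So a congruence between two of our solutions sends each point of the first set $Z$ to within distance $R$ of a unique point of the second. By \eqref{eq:gap}, this bijection preserves the relation of being consecutive. The points $\kappa x_p$ have three neighbors and all other points have two. We thus get an automorphism of the abstract graph $(\mathscr V,\mathscr E)$ which carries one family $(m_e)$ to the other. This proves the second assertion.

It also gives a homomorphism from $\Sym(u)$ to the automorphism group of the graph. By (M.3), an automorphism $\pi$ in its image preserves each $G$-orbit of edges. We claim that $\pi$ is induced by an element of $G$. After composing with such an element, $\pi$ maps some spoke to itself. It fixes both ends, since only the outer end meets edges of negative weight.

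Next, the three edges at any vertex lie in distinct orbits. Indeed, suppose $g\neq1$ maps $[p,q]$ to an edge containing $p$. Since $G$ acts freely on $\mathscr V$, we have $gq=p$. Only mirror bars join two vertices of one orbit, so $g$ is the reflection preserving $[p,q]$. Therefore $\pi$ fixes the neighbors of each vertex that it fixes. By connectedness it is the identity, which proves the claim.

It remains to show that the kernel $\Gamma$ of the homomorphism, which contains $O(N-d)$, equals $O(N-d)$. The orbit of $\kappa x_p$ under $\Gamma$ stays within distance $R$ of this point. Its circumcenter is fixed by $\Gamma$, hence by $O(N-d)$, so it lies in $\R^d$. These circumcenters are $\kappa(x_p^0+o(1))$, so they affinely span $\R^d$. Thus $\Gamma$ fixes $\R^d$ pointwise.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Assume (i). By Proposition~\ref{pr:sol}, Lemma~\ref{le:exact} and \eqref{eq:en}, for every large $\ell$ there are at least $c\,\ell^{3n}$ non congruent bound states as in (iii) with energy at most $C\ell^{10}$. Here $c$ and $C$ depend on $n$ but not on $\ell$. Since $n$ can be chosen with $3n>10M$, this proves (iii) and the last assertion of the theorem. Clearly (iii) implies (ii).

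For completeness we recall the argument of \cite{EL} for (ii)$\Rightarrow$(i). If (i) fails, we may assume that $u$ is odd in $x_1$. Note that $u\in H^2(\R^N)$. Multiplying \eqref{eq:nls} by $\partial_1u$ and integrating over $\{x_1>0\}$ gives $\int_{\{x_1=0\}}(\partial_1u)^2=0$. So $u\,{\bf 1}_{\{x_1>0\}}$ is an $H^2$ solution of a linear Schr\"odinger equation with bounded potential, and it vanishes on a half space. By unique continuation $u=0$, a contradiction. \qed

\section{Examples and the remaining groups}\label{se:ex}

A bound state tends to $0$ at infinity, so $\Sym(u)$ preserves the compact set where $|u|$ is maximal and has a fixed point. After a translation it is a closed subgroup of $O(N)$. Theorem~\ref{th:main} therefore covers all discrete symmetry groups.

\medskip

\noindent{\bf Example 9.1:} Let $N=2$. An infinite closed subgroup of $O(2)$ contains $SO(2)$, and then $u$ is radial. So the complete list of symmetry types of planar bound states is as follows: $O(2)$, the dihedral groups $D_k$ and the rotation groups $C_k$, $k\geq1$, all with $\chi=1$; and the rotation groups $C_{2k}$, $k\geq1$, with a generator reversing the sign.

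\medskip

\noindent{\bf Example 9.2:} For every $N\geq2$ there are bound states with $u(-x)=-u(x)$ and no other symmetry, although no bound state is odd in a single variable.

\medskip

\noindent{\bf Example 9.3:} The equation $\Delta u-u+u^3=0$ in $\R^3$ has bound states whose symmetry group is exactly that of any given Platonic solid. It also has chiral ones, whose symmetry group is exactly the rotation group of the solid.

\medskip

The groups $G\times O(N-d)$ with $d\geq2$ are the only candidates for the symmetry group of a finite set of non collinear points, so they mark the limit of the present method. We do not decide which other closed subgroups of positive dimension occur when $N\geq3$. In $\R^3$ the only case left is that of nonradial bound states invariant under all rotations about an axis.

\end{document}
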